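\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,theorem}

\let\eps=\varepsilon \let\kappa=\varkappa
\newcommand\norm[1]{\left\|#1\right\|}
\newcommand\jb[1]{\langle#1\rangle}
\newcommand\dist{\mathop{\mathrm{dist}}}
\newcommand\sys{\mathsf S}
\newcommand\qed{\ifhmode\unskip\nobreak\fi\quad
   \ifmmode\square\else\hbox{$\square$}\fi}
\newcommand\proof[1]{\noindent\textit{Proof#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
{\theorembodyfont{\normalfont}\newtheorem{rem}[theorem]{Remark}
                        \newtheorem{defn}[theorem]{Definition}}

\begin{document}

\begin{center}
\Large\bf VARIATIONAL PRINCIPLE FOR THE INTRINSIC ESSENTIAL SPECTRAL RADIUS OF WEIGHTED SHIFT
OPERATORS AND NATURAL BOUNDARIES OF DYNAMICAL DETERMINANTS
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
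\end{center}

\renewcommand\abstractname{}
\begin{abstract}
For a hyperbolic system of finite smoothness, the variational formulae of Gundlach--Latushkin and
Baladi--Tsujii bound the essential spectral radius of transfer and weighted shift operators in
specially chosen spaces. We prove that for expanding mappings of the circle and Anosov
diffeomorphisms of surfaces these formulae are generically exact in a sense that involves
\emph{no} choice of a space. The circle they define is the natural boundary of the dynamical
determinant and of the correlation series, so no Banach space gives a smaller essential spectral
radius. The same formulae give the exact threshold of stability of Ruelle resonances. The results
hold for generic weights, generic mappings and generic area-preserving mappings. In every dimension
we show that the number of resonances of a generic $C^\infty$ system obeys no prescribed bound.
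\end{abstract}

\bigskip

\quad\parbox{13cm}{\textbf{Keywords:} {\itshape weighted shift, transfer operator, variational
principle, essential spectral radius, Ruelle resonance, natural boundary}

\medbreak \textbf{2020 MSC:} 37C30; 37D20; 37D35; 47B37}

\vspace{5mm} \tableofcontents

\section{Introduction}\label{s1}

This article studies the variational formulae for the essential spectral radius of transfer and
weighted shift operators. We ask whether they describe the operators themselves or only the spaces
in which the operators are placed.

Let $X$ be a closed connected Riemannian manifold with volume $m$. Let $\alpha\!:X\to X$ be an
expanding mapping or an Anosov diffeomorphism, let $\varphi$ be a real function on $X$, and put
$S_k\varphi=\sum_{i<k}\varphi\circ\alpha^i$. Three objects are attached to these data:

a) the \emph{weighted shift} operator
\begin{equation*}
 Lu=e^{\varphi}\,u\circ\alpha,
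\end{equation*}
whose adjoint with respect to $\jb{u,v}=\int uv\,dm$ is a transfer operator;

b) the \emph{correlation series}
\begin{equation*}
 C_{u,v}(z)=\sum_{k\ge0}z^k\jb{L^ku,v},\qquad u,v\in C^\infty(X);
\end{equation*}

c) the \emph{dynamical determinant}
\begin{equation*}
 \Delta(z)=\exp\Biggl(-\sum_{k\ge1}\frac{z^k}{k}\sum_{\alpha^k(q)=q}
 \frac{e^{S_k\varphi(q)}}{|\det(1-D\alpha^k(q))|}\Biggr).
\end{equation*}
The reciprocals of the zeros of $\Delta$ are the \emph{Ruelle resonances}. They govern the
asymptotics of the correlations $\jb{L^ku,v}$.

The spectral radius of $L$ in $L^1(X,m)$ is well understood. Antonevich, Bakhtin and Lebedev
\cite{ABL} proved, for arbitrary dynamical systems, a variational principle of the form
\begin{equation}\label{e1}
 \ln r(L)=\max_{\mu\in M_\alpha}\bigl(\mu(\varphi)+\tau(\mu)\bigr),
\end{equation}
where $M_\alpha$ is the set of invariant probability measures and $\tau$ is their $t$-entropy. For
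expanding mappings $\tau(\mu)=h(\mu)-\chi^u(\mu)$, where $h$ is the Kolmogorov--Sinai entropy and
$\chi^u$ is the sum of the positive Lyapunov exponents (see \cite{LS,BK,BL}).

To see the resonances one has to pass to spaces of smooth functions or of distributions. The
resonances are then the eigenvalues lying outside the \emph{essential} spectral radius. For
expanding mappings this theory is due to Ruelle \cite{Ru1,Ru2}. Following \cite{CI,CL}, Gundlach and
Latushkin \cite{GL} computed the essential spectral radius of the transfer operator in $C^r(X)$. On
the circle its logarithm equals
\begin{equation}\label{e2}
 \max_{\mu\in M_\alpha}\bigl(\mu(\varphi)+\tau(\mu)-r\chi^u(\mu)\bigr).
\end{equation}
For Anosov diffeomorphisms Kitaev \cite{Kit} found a disc in which $\Delta$ is holomorphic, and
suitable anisotropic spaces were built in \cite{BKL,GoL,BT,FRS} and elsewhere. Baladi and Tsujii
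\cite{BT} reached Kitaev's bound for the essential spectral radius and gave it a variational form.
The book \cite{Bal} contains an account of this theory.

These results differ from \eqref{e1} in an important respect. The essential spectral radius depends
on the space, and its computation in one space does not exclude a better space. The size of the
largest disc in which the correlation series are meromorphic has no such defect. So the question is
whether the variational formulae give \emph{this} disc.

The partial answers known to us concern special systems or non-sharp radii. Zeta functions with
non-polar singularities exist for symbolic systems \cite{Pol}. J\'ez\'equel \cite{Jez} designed
weights on a linear horseshoe whose determinants can be prescribed almost at will. Lower bounds
valid in large classes of spaces are known for discontinuous interval mappings \cite{BCJ}. In the
analytic category nontrivial resonances were obtained by perturbation in \cite{Ad,BN}.

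We answer the question for all expanding mappings of the circle and all Anosov diffeomorphisms of
surfaces. For generic data of finite smoothness the circle given by the variational formula is a
\emph{natural boundary} of $\Delta$ and of $C_{u,v}$. For example, for a generic area-preserving
Anosov diffeomorphism of the two-torus of class $C^k$, $k\ge2$, the natural boundary is
\begin{equation}\label{e3}
 |z|=\exp\Bigl(-P\bigl(-\tfrac{k+1}{2}\ln J^u\bigr)\Bigr),
\end{equation}
where $P$ is the topological pressure and $J^u$ is the unstable Jacobian. The reason is a stronger
fact: arbitrarily small perturbations create arbitrarily many resonances near any point below the
variational bound. In higher dimensions the same happens below an explicit positive bound, but
there we do not determine the sharp value.

The method has several predecessors. Changing the weight of a long word without self-overlaps leads
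to a delay equation, as in Lind's perturbation theory of subshifts \cite{Lind}; the examples of
\cite{Pol,Jez} are also of renewal type. The parametrization of orbit segments by mixed boundary
data goes back to Shilnikov \cite{Sh} and was used for transfer operators by Rugh \cite{Rugh}. The
splitting of frequencies into cones is that of \cite{BT,FRS}. Our contribution is to perturb
exponentially many orbit segments at once, in such a way that all of them produce the \emph{same}
operator of rank one. Their number supplies the entropy term and their size supplies the Lyapunov
term of the variational formula.

Section \ref{s2} introduces the smooth spectral potential and lists the known results we use. The
main theorems are formulated in Section \ref{s3}. All of them follow from the Resonance Creation
Theorem, whose proof occupies Sections \ref{s4}--\ref{s7}. We choose the orbits, construct the
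perturbation, compute its return operator, and solve the delay equation. Section \ref{s8} deduces
the Variational Principle and its companions.

\section{Smooth spectral potential. Starting properties}\label{s2}

A \emph{system} is a pair $\sys=(\alpha,\varphi)$, where $\alpha$ is an expanding mapping or a
topologically mixing Anosov diffeomorphism of $X$. It is \emph{of class} $r$, where $0<r\le\infty$,
if $\alpha\in C^{r+1}$ and $\varphi\in C^r$. It is \emph{smooth} if $r=\infty$. It is
\emph{low-dimensional} if $X$ is the circle, or if $X$ is a surface and $\alpha$ is Anosov; mixing
is then automatic. We consider three families of systems of class $r$:

\smallskip
(W) \ $\alpha\in C^\infty$ is fixed and $\varphi$ varies;

(M) \ $\varphi=0$ and $\alpha$ varies;

(V) \ $\varphi=0$ and $\alpha$ varies among the Anosov diffeomorphisms preserving $m$.

\smallskip\noindent
By $\mathcal X^r$ we denote the closure of the set of smooth systems in any one of these families.
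It is a Polish space. For integer $r$ and low-dimensional systems it is the whole family. A property
is \emph{generic} if it holds on a residual set.

Let $J^u$ and $J^s$ be the absolute values of the Jacobians of $\alpha$ along the unstable and
stable bundles $E^u$ and $E^s$. For expanding mappings $E^s=0$. For a nonnegative invariant measure
$\nu$ and for $\mu\in M_\alpha$ put
$$
 \chi^u(\nu)=\nu(\ln J^u),\qquad \chi^s(\nu)=-\nu(\ln J^s),\qquad
 F(\mu)=\mu(\varphi)+h(\mu)-\chi^u(\mu).
$$

\begin{defn}
The \emph{smooth spectral potential} of a low-dimensional system is
\begin{equation}\label{e4}
 \lambda_r(\sys)=\max_{\mu\in M_\alpha}\bigl(F(\mu)-r\kappa(\mu)\bigr),\qquad 0<r<\infty.
\end{equation}
Here $\kappa(\mu)=\chi^u(\mu)$ on the circle. On a surface
$$
 \kappa(\mu)=\min_{\nu_1+\nu_2=\mu}\,\max\bigl\{\chi^s(\nu_1),\,\chi^u(\nu_2)\bigr\},
$$
where the minimum is taken over nonnegative invariant measures $\nu_1,\nu_2$.
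\end{defn}

On the circle \eqref{e4} is \eqref{e2}. On a surface it is the Baladi--Tsujii bound, as the next
proposition shows. Put
$$
 P_s(t)=\max_{\mu\in M_\alpha}\bigl(F(\mu)-t\chi^s(\mu)\bigr),\qquad
 P_u(t)=\max_{\mu\in M_\alpha}\bigl(F(\mu)-t\chi^u(\mu)\bigr).
$$

\begin{prop}\label{p1}
On a surface
\begin{equation}\label{e5}
 \lambda_r=\min_{0\le t\le r}\max\bigl\{P_s(t),\,P_u(r-t)\bigr\},
\end{equation}
and there are ergodic measures $\mu_1,\mu_2$ such that
\begin{equation}\label{e6}
 \frac{F(\mu_1)-\lambda_r}{\chi^s(\mu_1)}+\frac{F(\mu_2)-\lambda_r}{\chi^u(\mu_2)}=r.
\end{equation}
On the circle \eqref{e6} holds with the first summand omitted. In both cases $\lambda_r$ is
continuous on $\mathcal X^r$.
\end{prop}

\proof. The functions $P_s$ and $P_u$ are topological pressures, so the maxima are attained at
ergodic measures. This settles \eqref{e6} on the circle.

On a surface both functions are continuous and strictly decreasing, and $P_s(0)=P_u(0)$. Hence the
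right-hand side of \eqref{e5} equals $\Lambda=P_s(t)=P_u(r-t)$ for some $t\in(0,r)$. Let
$\mu=\nu_1+\nu_2$, where $\nu_1=\theta\mu_1$, $\nu_2=(1-\theta)\mu_2$ and $\mu_i\in M_\alpha$. Since
$F$ is affine,
\begin{multline*}
 F(\mu)-r\max\{\chi^s(\nu_1),\chi^u(\nu_2)\}\\
 \le\theta\bigl(F(\mu_1)-t\chi^s(\mu_1)\bigr)
 +(1-\theta)\bigl(F(\mu_2)-(r-t)\chi^u(\mu_2)\bigr)\le\Lambda .
\end{multline*}
Both inequalities are equalities when $\mu_1,\mu_2$ are ergodic maximizers for $P_s(t)$ and
$P_u(r-t)$, and $\theta$ is such that $\chi^s(\nu_1)=\chi^u(\nu_2)$. This proves \eqref{e5}. For
these measures the summands in \eqref{e6} are $t$ and $r-t$.

Continuity follows from structural stability, because the pressure is Lipschitz in the uniform norm
of the potential. \qed

\medskip

We shall rely on the following known results. For expanding mappings see \cite{Ru1,Ru2,GL} and
\cite[Chapters 2, 3]{Bal}. For diffeomorphisms, parts a) and b) are in \cite{BT}, the continuity in
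a) is in \cite{GoL} and \cite[Chapter 5]{Bal}, and part c) is in \cite{FRS}. All inclusions of
spaces are continuous.

\begin{theorem}\label{known}
a) For a smooth system $\Delta$ is entire and every $C_{u,v}$ is meromorphic in $\mathbb C$. A point
is a zero of $\Delta$ if and only if it is a pole of some $C_{u,v}$. The zeros of $\Delta$ depend
continuously on $\sys\in\mathcal X^\infty$.

b) For a low-dimensional system of class $r<\infty$, in the disc $|z|<e^{-\lambda_r}$ the function
$\Delta$ is holomorphic, the functions $C_{u,v}$ are meromorphic, and zeros and poles correspond as
in a). For every $\rho>e^{\lambda_r}$ there is a Banach space $B\subset\mathcal D'(X)$ containing
$C^\infty(X)$ densely, on which $u\mapsto g\,u\circ\alpha$ is bounded for all $g\in C^r(X)$ and
$r_{\rm ess}(L|B)<\rho$.

c) Let the system be smooth and let $\rho>0$. For every sufficiently large $\beta$ there is a Hilbert
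space $\mathcal H$ on which $L$ is bounded and $r_{\rm ess}(L|\mathcal H)<\rho/2$, with the
following properties. The space $\mathcal H$ and its dual $\mathcal H^*$ with respect to
$\jb{\cdot,\cdot}$ contain $C^\infty(X)$ densely and lie in the Sobolev space $H^{-\beta}(X)$.
Microlocally, $\mathcal H$ coincides with $H^\beta$ in a conic neighborhood of the annihilator of
$E^u$, and $\mathcal H^*$ does so in a conic neighborhood of the annihilator of $E^s$.
\textup{(}For expanding mappings $\mathcal H=H^{-\beta}(X)$.\textup{)}
\end{theorem}

For a low-dimensional system of class $r$ we denote by $\mathrm{Res}_r(\sys)$ the set of its
resonances of modulus greater than $e^{\lambda_r}$.

\section{Formulation of the Variational Principle}\label{s3}

\begin{defn}
A Banach space $B$ with $C^\infty(X)\subset B\subset\mathcal D'(X)$ is \emph{admissible} if it
carries a bounded operator, again denoted by $L$, whose powers act on $C^\infty(X)$ as the powers of
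the weighted shift. The \emph{intrinsic essential spectral radius} $r_{\rm int}(L)$ is the infimum
of $r_{\rm ess}(L|B)$ over all admissible spaces.
\end{defn}

We call a circle a \emph{natural boundary} of a function meromorphic inside it if the function has
no meromorphic continuation across any point of the circle.

\begin{theorem}\label{t1}
{\bf [Variational Principle]\,} Let $0<r<\infty$, and let $\mathcal X^r$ be a family of
low-dimensional systems of type \textup{(W)}, \textup{(M)} or \textup{(V)}. For a generic
$\sys\in\mathcal X^r$ the circle $|z|=e^{-\lambda_r(\sys)}$ is the natural boundary of $\Delta$. It
is also the natural boundary of $C_{u,v}$ for a generic pair $u,v\in C^\infty(X)$. Moreover,
\begin{equation}\label{e7}
 \ln r_{\rm int}(L)=\max_{\mu\in M_\alpha}\bigl(\mu(\varphi)+h(\mu)-\chi^u(\mu)-r\kappa(\mu)\bigr).
\end{equation}
\end{theorem}

\begin{theorem}\label{t2}
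{\bf [Threshold of stability]\,} In the same setting let $\Sigma(\sys)$ be the set of all limits of
resonances of smooth systems tending to $\sys$ in $\mathcal X^r$. For every $\sys\in\mathcal X^r$
this set contains the disc $\{|w|\le e^{\lambda_r(\sys)}\}$. The equality
\begin{equation}\label{e8}
 \Sigma(\sys)=\{|w|\le e^{\lambda_r(\sys)}\}\cup\mathrm{Res}_r(\sys)
\end{equation}
holds for every $\sys$ in case \textup{(W)}, and for a generic $\sys$ in cases \textup{(M)} and
\textup{(V)}.
\end{theorem}

\begin{theorem}\label{t3}
{\bf [Arbitrary dimension]\,} Consider any of the three families on a manifold of any dimension.

a) If $r<\infty$, then the determinant of a generic $\sys\in\mathcal X^r$ has no meromorphic
continuation to $\mathbb C$.

b) Let $N\!:(0,1)\to\mathbb R$ be any function. For a generic $\sys\in\mathcal X^\infty$ there are
arbitrarily small $\rho>0$ such that $\sys$ has more than $N(\rho)$ resonances of modulus greater
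than $\rho$.
\end{theorem}

\begin{rem}
1) Genericity cannot be dropped in Theorem \ref{t1}, since $r_{\rm int}(L)=0$ for smooth systems.

2) In case (V) on a surface we have $\chi^s=\chi^u$ and $\kappa=\chi^u/2$. With $r=k-1$ this gives
\eqref{e3}.

3) Take $N(\rho)=e^{1/\rho}$ in Theorem \ref{t3}. Then a generic $C^\infty$ mixing Anosov
diffeomorphism has a determinant of infinite order. Also, the sum of the $k$-th powers of its
resonances, which is the spectral side of the trace formula, converges absolutely for no $k$.
\end{rem}

All three theorems come from one perturbation result. Put $d=\dim X$ and
$$
 \Gamma=2\max_X\max\bigl\{\norm{D\alpha},\norm{(D\alpha)^{-1}}\bigr\}.
$$
Define a continuous function on $\mathcal X^r$ by
$$
 \rho_r(\sys)=\begin{cases}e^{\lambda_r(\sys)}&\text{for low-dimensional systems,}\\
 e^{-\norm\varphi_\infty}\,\Gamma^{-d-2r-4}&\text{otherwise.}\end{cases}
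$$

\begin{theorem}\label{t4}
{\bf [Resonance Creation Theorem]\,} Let $0<r<\infty$, let $\sys\in\mathcal X^r$ be smooth, and let
$0<\rho<\rho_r(\sys)$. Then there are smooth systems $\sys_j\to\sys$ in $\mathcal X^r$ such that the
number of distinct resonances of $\sys_j$ in any open set meeting the circle $|w|=\rho$ tends to
infinity.
\end{theorem}

Here is a heuristic explanation of the value $\rho_r$ on a surface; it is not used in the proofs. A
square of side $e^{-j}$ reaches unit length after $n_1\approx j/\chi^s(\mu_1)$ steps backwards if
its past is typical for $\mu_1$. It reaches unit length after $n_2\approx j/\chi^u(\mu_2)$ steps
forwards if its future is typical for $\mu_2$. A perturbation of class $r$ may have relative size
$e^{-rj}$ on each such square. Together the squares create a feedback with delay $n=n_1+n_2$ and
strength $\exp(n_1F(\mu_1)+n_2F(\mu_2)-rj)$. By \eqref{e6} this strength is $e^{n\lambda_r}$. Like a
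corner entry added to a long Jordan block, the feedback should produce a circle of eigenvalues of
radius $e^{\lambda_r}$.

\section{Orbit segments with a single return}\label{s4}

In Sections \ref{s4}--\ref{s7} we fix $\sys$, $r$ and $\rho$ as in Theorem \ref{t4}. In the
low-dimensional case $\mu_1,\mu_2$ are the measures from \eqref{e6}; otherwise they are any ergodic
measures. For expanding mappings everything related to the stable direction is to be omitted, and
$n_1=0$.

We also fix a small $\eta>0$, to be specified in Lemma \ref{l3}. All statements are made for large
$j$. The constants $C,C_k$ do not depend on $j$ or on the orbit considered. The constants in
$O(\eta j)$ do not depend on $\eta$ either.

\begin{lemma}\label{l1}
There are a point $q_*$, a number $\eps_0>0$, integers
$$
 n_1=\frac{j}{\chi^s(\mu_1)}+o(j),\qquad n_2=\frac{j}{\chi^u(\mu_2)}+o(j),\qquad n=n_1+n_2,
$$
and sets $E_j$ of fixed points of $\alpha^n$ with the following properties:

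a) $\max_{q\in E_j}\dist(q,q_*)\to0$, and $\dist(\alpha^iq,q_*)\ge\eps_0$ for $q\in E_j$, $0<i<n$;

b) $\sum_{q\in E_j}\exp S_n(\varphi-\ln J^u)(q)\ge\exp\bigl(n_1F(\mu_1)+n_2F(\mu_2)-O(\eta j)\bigr)$;

c) for $q\in E_j$ one has
\begin{align*}
 -S_l\ln J^s(\alpha^iq)&=l\chi^s(\mu_1)+O(\eta j)\quad\text{if}\ \ 0\le i\le i+l\le n_1,\\
 S_l\ln J^u(\alpha^iq)&=l\chi^u(\mu_2)+O(\eta j)\quad\text{if}\ \ n_1\le i\le i+l\le n.
\end{align*}
\end{lemma}

\proof. A Markov partition \cite{Bow,PU} gives a two-sided mixing subshift of finite type
$(Y,\sigma)$ and a continuous surjection $\pi\!:Y\to X$ with $\pi\sigma=\alpha\pi$. Each point has a
bounded number of periodic codes. Fix a symbol. Call an admissible word a \emph{loop} if it begins
with this symbol and may be followed by it. Loops can be concatenated freely.

Lift $\mu_i$ to an ergodic measure on $Y$. Apply the Birkhoff and Shannon--McMillan--Breiman
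theorems, and complete typical words to loops by a bounded number of symbols. For large $M$ we get a
set $\mathcal A_i$ of exactly $\lceil e^{M(h(\mu_i)-\eta)}\rceil$ loops of length $M$, along each of
which the averages of $\varphi$, $\ln J^u$, $\ln J^s$ are within $\eta$ of their $\mu_i$-integrals.

Let $Y'$ be the subshift formed by all concatenations of loops from $\mathcal A_1\cup\mathcal A_2$.
For large $M$ its entropy is less than that of $\alpha$, so $\pi(Y')\ne X$. Fix
$A\in\mathcal A_2$. Consider the sequences $c=\ldots AA\,w_*AA\ldots$, where $w_*$ is a loop
containing the zero coordinate. They are dense in $Y$, so we can choose one with
$q_*:=\pi(c)\notin\pi(Y')$.

The points $\pi(\sigma^ic)$ approach $\pi(Y')$ as $|i|\to\infty$. In particular $q_*$ is not
periodic, and so $\pi(\sigma^ic)\ne q_*$ for $i\ne0$. Hence the distance $2\eps_0$ from $q_*$ to
$\pi(Y')\cup\{\pi(\sigma^ic):i\ne0\}$ is positive.

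Put $k=\lfloor\sqrt j\rfloor$. Let $E_j$ be the image under $\pi$ of the periodic sequences with
repeating block
$$
 w_*A^kw_1w_2A^k,
$$
with the zero coordinate placed in $w_*$ as in $c$. Here $w_1$ is any concatenation of
$\lfloor j/(M\chi^s(\mu_1))\rfloor$ loops from $\mathcal A_1$, and $w_2$ is any concatenation of
$\lfloor j/(M\chi^u(\mu_2))\rfloor$ loops from $\mathcal A_2$. Let $n$ be the length of the block.
For diffeomorphisms let $n_1$ be the coordinate at which $w_2$ begins.

A window of radius $kM/3$ in such a sequence either misses all copies of $w_*$, and then occurs in
$Y'$, or lies in $A^kw_*A^k$, and then occurs in $c$ in the same position relative to $w_*$. This
gives a). Properties b) and c) follow from the choice of $\mathcal A_i$, since $w_*$ and $A^k$ have
length $o(j)$. \qed

\medskip

Choose smooth coordinates $(x,y)$ centered at $q_*$ in which the local unstable and stable manifolds
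of $q_*$ are $\{y=0\}$ and $\{x=0\}$. Replacing $x_1$ by the integral of the density of $m$ from $0$
to $x_1$, we may assume that $dm=dx\,dy$. Let $\Pi=[-\eps,\eps]^d$, where $\eps>0$ is small and
independent of $j$.

\begin{lemma}\label{l2}
Let $q\in E_j$. For every $p=(x,y)\in\Pi$ there is a unique orbit segment
$\gamma_0(p),\dots,\gamma_n(p)$ such that $\gamma_0$ has second coordinate $y$, $\gamma_n$ has first
coordinate $x$, and $\dist(\gamma_i,\alpha^iq)\le C\eps$, with $C$ independent of $\eps$. Moreover:

a) for some $\vartheta\in(0,1)$ depending only on $\alpha$, and for all $k$,
\begin{equation}\label{e9}
 \norm{\partial_x\gamma_i}_{C^k(\Pi)}\le C_k\vartheta^{\,n-i},\qquad
 \norm{\partial_y\gamma_i}_{C^k(\Pi)}\le C_k\vartheta^{\,i};
\end{equation}

b) $\gamma_0\to(0,y)$ and $\gamma_n\to(x,0)$ in $C^\infty(\Pi)$ as $j\to\infty$, uniformly in $q$;

c) the function $a_q=e^{S_n\varphi\circ\gamma_0}\,|\det D\gamma_0|$ satisfies
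$$
 \norm{\ln\bigl(a_q/a_q(0)\bigr)}_{C^k(\Pi)}\le C_k,\qquad
 \bigl|\ln a_q(0)-S_n(\varphi-\ln J^u)(q)\bigr|\le C.
$$
\end{lemma}

\proof. Use exponential charts at the points $\alpha^iq$. The relations
$\gamma_{i+1}=\alpha(\gamma_i)$ and the two boundary conditions form an equation in the space of
finite sequences with the maximum norm. Its derivatives of each order are bounded independently of
$n$. Its linearization at the orbit of $q$ is
$$
 \theta_{i+1}-D\alpha(\alpha^iq)\,\theta_i=f_i,\qquad dy(\theta_0)\ \text{and}\ dx(\theta_n)\
 \text{prescribed}.
$$
Since $q$ is close to $q_*$, the boundary conditions are a small perturbation of those prescribing
the stable component of $\theta_0$ and the unstable component of $\theta_n$. The latter problem is
solved by summing the stable components forwards and the unstable ones backwards. So the
linearization has a uniformly bounded inverse. For $\vartheta$ close to $1$ the same is true in the
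maximum norms with weights $\vartheta^{-2i}$ and $\vartheta^{-2(n-i)}$, and these bounds persist at
nearby segments.

The implicit function theorem now gives existence, uniqueness and uniform $C^k$ bounds for the
$\gamma_i$. The weighted bounds give \eqref{e9} for $k=0$ with $\vartheta^2$ in place of
$\vartheta$. The interpolation inequality
$\norm f_{C^k}^2\le C_k\norm f_{C^0}\norm f_{C^{2k}}$ then gives a).

The forward orbit of any limit point of $\gamma_0(p)$ stays $C\eps$-close to that of $q_*$. So this
point lies in $\{x=0\}$. In the same way the limit points of $\gamma_n(p)$ lie in $\{y=0\}$. Together
with a) this proves b).

Let $P_i(p)$ be the image under $D\alpha^i$ of the plane $\{dy=0\}$ at $\gamma_0(p)$. We have
$D\alpha^n\,\partial_x\gamma_0=\partial_x\gamma_n$. Hence, up to a term bounded in every $C^k$,
$$
 \ln a_q=\sum_{i<n}\Bigl(\varphi(\gamma_i)-\ln\mathrm{Jac}\bigl(D\alpha(\gamma_i)|P_i\bigr)\Bigr).
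$$
The recursion $P_{i+1}=D\alpha(\gamma_i)P_i$ contracts planes close to $E^u$ at a uniform exponential
rate. Differentiate it and use \eqref{e9}. We find that the $P_i$ are uniformly bounded in every
$C^k$, and that $DP_i$ is exponentially small in $\min\{i,n-i\}$. By interpolation the same is true
of all derivatives of positive order of the $i$-th summand. This proves the first estimate in c).

Finally, $P_i$ is exponentially close in $i$ to $E^u(\gamma_i)$. Also $\gamma_i$ is exponentially
close in $\min\{i,n-i\}$ to $\alpha^iq$, because the orbit of $q$ is one of our segments. The second
estimate now follows from the H\"older continuity of $J^u$. \qed

\medskip

The mapping $\gamma_{n_1}$ is a diffeomorphism of $\Pi$ onto a set $G_q$, and its inverse is
$$
 \Phi=\bigl(x\circ\alpha^{n_2},\ y\circ\alpha^{-n_1}\bigr).
$$
For small $\eps$ the sets $G_q$, $q\in E_j$, are pairwise disjoint. Indeed, if two of them meet,
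then the corresponding periodic orbits are $2C\eps$-close at all times, and they coincide by
expansiveness.

Put $G=\bigcup_qG_q$. For small $\eps$ all the sets $\gamma_0(\Pi)$ lie in the ball of radius
$\eps_0/2$ about $q_*$. By Lemma \ref{l1}\,a), all the sets $\gamma_i(\Pi)$ with $0<i<n$ lie outside
this ball. Therefore
\begin{equation}\label{e10}
 \alpha^i(G)\cap G=\varnothing,\qquad 0<i<n.
\end{equation}

\section{The perturbation and its size}\label{s5}

We first choose a differential operator $Z$, independent of $j$, whose coefficients are smooth, real
and supported in the interior of $\Pi$.

In case (W) let $Z$ be multiplication by $b_1(x)b_2(y)$, where $b_1(0)=b_2(0)=1$.

In cases (M) and (V) take bump functions $H_1(x)$, $H_2(y)$ such that $b_1=-\partial_{x_1}H_1$ and
$b_2=\partial_{y_1}H_2$ are equal to $1$ at the origin. Let $Z$ be the divergence-free vector field
$$
 Z=H_1b_2\,\partial_{x_1}+b_1H_2\,\partial_{y_1}.
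$$
For expanding mappings we put $b_2=1$, and $Z=H_1\partial_{x_1}$ in case (M). In all cases
\begin{equation}\label{e11}
 \int_\Pi v(0,y)\,Z\bigl[u(x,0)\bigr]\,dx\,dy=\int b_1(x)u(x,0)\,dx\cdot\int b_2(y)v(0,y)\,dy .
\end{equation}

Put $Z_q=(a_q(0)/a_q)\,Z$. By Lemma \ref{l2}\,c) its coefficients are uniformly bounded in every
$C^k$. Carry $Z_q$ over to $G_q$ by means of $\gamma_{n_1}$, and sum over $q\in E_j$. The result is a
smooth function or vector field $W$ on $X$, supported in $G$. Put
\begin{equation}\label{e12}
 t=\rho^n\Bigl(\,\sum_{q\in E_j}a_q(0)\Bigr)^{-1}.
\end{equation}

In case (W) let $\sys_j=(\alpha,\varphi+tW)$. In cases (M) and (V) let
$\sys_j=(\alpha\circ\exp(tW),0)$, where $\exp(tW)$ is the flow of $W$. In case (V) the measure
$a_q\,dx\,dy$ is the pull-back of $m$ by $\gamma_{n_1}$, so this flow preserves $m$. In all cases the
weighted shift operator of $\sys_j$ is
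\begin{equation}\label{e13}
 L_j=e^{tW}L=L+VL,\qquad V=e^{tW}-1 .
\end{equation}

\begin{lemma}\label{l3}
If $\eta$ is small enough, then $t\to0$ and $\sys_j\to\sys$ in $\mathcal X^r$.
\end{lemma}

\proof. For the second assertion it suffices to show that $tW\to0$ in $C^r$ when $W$ is a function,
and in $C^{r+1}$ when $W$ is a vector field.

We use the following consequence of the chain rule. Suppose that along an orbit segment
$\norm{D\alpha^l}\le Ae^{l\chi}$ on every subsegment of length $l$, where $A\ge1$ and $\chi>0$. Then
at the initial point
\begin{equation}\label{e14}
 \norm{D^k\alpha^l}\le C_kA^{2k-1}e^{kl\chi}.
\end{equation}
Indeed, for $k\ge2$ the derivative $D^k\alpha^{i+1}$ equals $D\alpha\cdot D^k\alpha^i$ plus terms
containing at least two derivatives of $\alpha^i$ of total order $k$. By induction on $k$ these terms
are $O(A^{2k-2}e^{ki\chi})$. It remains to multiply them by $Ae^{(l-i)\chi}$ and to sum over $i<l$.
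The same estimate applies to $\alpha^{-1}$.

Let the system be low-dimensional. Then $\norm{D\alpha^{\pm l}}$ is comparable with the derivative
along $E^u$ or $E^s$, respectively. By \eqref{e9} and H\"older continuity, Lemma \ref{l1}\,c) holds
along all the segments $\gamma_i(p)$. So \eqref{e14} gives
$$
 \norm{D^k\Phi}\le e^{kj+O(\eta j)}\quad\text{on }G,\qquad 1\le k\le r+3 .
$$
The vector $\partial_x\gamma_{n_1}$ lies in the unstable cone, and its image $\partial_x\gamma_n$
under $D\alpha^{n_2}$ is bounded. Hence its length is at most $e^{-j+O(\eta j)}$. The same holds for
$\partial_y\gamma_{n_1}$, by symmetry. Thus $\norm{(D\Phi)^{-1}}\le e^{-j+O(\eta j)}$.

On $G_q$ we have $W=Z_q\circ\Phi$ for functions and $W=(D\Phi)^{-1}(Z_q\circ\Phi)$ for vector fields.
Differentiating these formulae, and interpolating for non-integer $r$, we see that the norm of $W$ in
$C^r$, respectively in $C^{r+1}$, is at most $e^{rj+O(\eta j)}$.

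On the other hand, \eqref{e6} gives $n_1F(\mu_1)+n_2F(\mu_2)=n\lambda_r+rj+o(j)$. So Lemmas
\ref{l1}\,b) and \ref{l2}\,c) imply
$$
 t\le\bigl(\rho e^{-\lambda_r}\bigr)^n\,e^{-rj+O(\eta j)}.
$$
Since $\rho<e^{\lambda_r}$ and $n$ is comparable with $j$, the lemma follows for small $\eta$.

In higher dimensions use $\norm{D^k\Phi}\le C_k\Gamma^{kn}$ and $\norm{(D\Phi)^{-1}}\le C$. They give
$\norm W_{C^k}\le C_k\Gamma^{2kn}$. Also $t\le C\bigl(\rho e^{\norm\varphi_\infty}\Gamma^d\bigr)^n$.
It remains to take $k=\lceil r\rceil+1$ and to recall the definition of $\rho_r$. \qed

\section{The return operator}\label{s6}

The effect of the perturbation on the spectrum is carried by the \emph{return operator}
$$
 K=L^{n_1}VL^{n_2}.
$$
Take the space $\mathcal H$ of Theorem \ref{known}\,c), with $\beta>d+1$ so large that
\begin{equation}\label{e15}
 \vartheta^{\beta/2}\,\Gamma^d\,e^{\norm\varphi_\infty}<\rho .
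\end{equation}
This choice depends only on $\sys$ and $\rho$, so it can be made before the choice of $\eps$.

We denote covectors in our chart by $\xi=(\xi_x,\xi_y)$ and $\zeta=(\zeta_x,\zeta_y)$, and write
$\jb\xi=(1+|\xi|^2)^{1/2}$. For a small $\delta>0$ consider the cones
$$
 \mathcal C_x=\{|\xi_y|\le\delta|\xi_x|\},\qquad \mathcal C_y=\{|\zeta_x|\le\delta|\zeta_y|\}.
$$
Let $\omega_x(\xi)$ be equal to $\jb\xi^{-\beta}$ on $\mathcal C_x$ and to $\jb\xi^{\beta}$ elsewhere.
Define $\omega_y$ in the same way by means of $\mathcal C_y$. Let $\psi$ be a smooth cut-off function
with small support, equal to $1$ near $q_*$. The microlocal description of $\mathcal H$ and
$\mathcal H^*$ gives
\begin{equation}\label{e16}
 \bigl\|\widehat{\psi u}/\omega_y\bigr\|_{L^2}\le C\norm u_{\mathcal H},\qquad
 \bigl\|\widehat{\psi v}/\omega_x\bigr\|_{L^2}\le C\norm v_{\mathcal H^*}.
\end{equation}
We take $\eps$ so small that $\psi=1$ on $\Pi$.

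Consider the two distributions that appear in \eqref{e11}:
$$
 \ell(u)=\int b_1(x)u(x,0)\,dx,\qquad \jb{f,v}=\int b_2(y)v(0,y)\,dy .
$$
The function $\hat f(\xi)=\hat b_2(\xi_y)$ is bounded and decays rapidly outside $\mathcal C_x$. So
$\hat f\omega_x\in L^2$. By \eqref{e16} and duality, $f$ belongs to $\mathcal H$ and is the limit in
$\mathcal H$ of its mollifications. In the same way $\ell\in\mathcal H^*$. Evaluating $\ell$ on the
mollifications of $f$ we obtain
\begin{equation}\label{e17}
 \ell(f)=b_1(0)b_2(0)=1 .
\end{equation}

\begin{prop}\label{p2}
The operator $K$ is bounded on $\mathcal H$. As $j\to\infty$, the operators $\rho^{-n}K$ converge in
norm to the rank one operator $u\mapsto\ell(u)f$.
\end{prop}

\proof. Let $u,v$ be smooth. The function $Ku$ is supported in the union of the disjoint sets
$\gamma_0(\Pi)$, $q\in E_j$. Changing variables by $\gamma_0$ we get
\begin{gather*}
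 \jb{Ku,v}=t\sum_{q\in E_j}a_q(0)\,B_q(u,v),\\[3pt]
 B_q(u,v)=\frac1t\int_\Pi\frac{a_q}{a_q(0)}\,(v\circ\gamma_0)\,
 \bigl(e^{tZ_q}-1\bigr)(u\circ\gamma_n)\,dx\,dy .
\end{gather*}
By \eqref{e12} the form $\rho^{-n}\jb{Ku,v}$ is a convex combination of the forms $B_q$. So it
suffices to prove that, along any sequence $q\in E_j$, the forms $B_q$ converge in norm on
$\mathcal H\times\mathcal H^*$ to the form \eqref{e11}.

By Lemma \ref{l2}\,b) the sets $\gamma_0(\Pi)$ and $\gamma_n(\Pi)$ lie in $\Pi$. Thus we may replace
$u,v$ by $\psi u,\psi v$ and regard them as functions on $\mathbb R^d$. Then
$$
 B_q(u,v)=(2\pi)^{-2d}\iint b_q(\zeta,\xi)\,\hat u(\zeta)\,\hat v(\xi)\,d\zeta\,d\xi,\qquad
 b_q(\zeta,\xi)=B_q\bigl(e^{i\zeta\cdot p},e^{i\xi\cdot p}\bigr).
$$

\emph{Step 1: estimates of the kernel.} We have $e^{tZ_q}-1=\int_0^te^{sZ_q}Z_q\,ds$. Hence $b_q$ is
the average over $s\in[0,t]$ of oscillatory integrals with the phases
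$$
 \xi\cdot\gamma_0+\zeta\cdot\gamma_n\circ h_s .
$$
Here $h_s$ is the flow of $Z_q$, or the identity in case (W). The amplitudes are supported in the
support of $Z$, and their $C^k$ norms are at most $C_k\jb\zeta$. In particular
\begin{equation}\label{e18}
 |b_q(\zeta,\xi)|\le C\jb\zeta .
\end{equation}
Since $t\to0$, we have $h_s\to\mathrm{id}$ in $C^\infty$. By Lemma \ref{l2}\,b) and the definition of
$Z_q$, the kernel $b_q$ converges pointwise to the kernel of the form \eqref{e11}.

Let $\zeta\notin\mathcal C_y$ and $\jb\xi\le2\vartheta^{-n/2}\jb\zeta$. By \eqref{e9} and Lemma
\ref{l2}\,b), the $x$-gradient of the phase equals $\zeta_x+o(\jb\zeta)$ in every $C^k$. Moreover
$|\zeta_x|$ is comparable with $|\zeta|$. Repeated integration by parts in $x$ gives
\begin{equation}\label{e19}
 |b_q(\zeta,\xi)|\le C_k\jb\zeta^{-k}\qquad\text{for all }k.
\end{equation}

Now let $\xi\notin\mathcal C_x$ and $\jb\zeta\le2\vartheta^{-n/2}\jb\xi$. A change of variables turns
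the phase into $\xi\cdot\gamma_0\circ h_{-s}+\zeta\cdot\gamma_n$, whose $y$-gradient equals
$\xi_y+o(\jb\xi)$ in every $C^k$. Integration by parts in $y$ gives
\begin{equation}\label{e20}
 |b_q(\zeta,\xi)|\le C_k\jb\zeta\jb\xi^{-k}\qquad\text{for all }k.
\end{equation}

\emph{Step 2: the main part.} Put $I_l=\{2^l\le\jb{\,\cdot\,}<2^{l+1}\}$ for $l\ge0$. Let
$\mathcal N$ be the union of the disjoint product sets
$$
 \{\zeta\in I_l\setminus\mathcal C_y,\ \xi\in I_k\cap\mathcal C_x\},\qquad
 \{\xi\in I_l\setminus\mathcal C_x,\ \zeta\in I_k\cap\mathcal C_y\}
$$
over all $k,l$ with $2^{k-l}\ge\vartheta^{-n/2}$. We claim that outside $\mathcal N$
$$
 |b_q(\zeta,\xi)|\,\omega_y(\zeta)\,\omega_x(\xi)\le C\jb\zeta^{1-\beta}\jb\xi^{-\beta}.
$$
If $\zeta\in\mathcal C_y$ and $\xi\in\mathcal C_x$, this is \eqref{e18}. If exactly one of these
inclusions fails, it follows from \eqref{e19} or \eqref{e20}. If both fail, use \eqref{e19} for
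$|\zeta|\ge|\xi|$ and \eqref{e20} for $|\zeta|<|\xi|$.

The majorant is square integrable, and each fixed pair $(\zeta,\xi)$ lies outside $\mathcal N$ for
large $j$. By dominated convergence, the Cauchy--Schwarz inequality and \eqref{e16}, the part of
$B_q$ coming from the complement of $\mathcal N$ converges in norm to the form \eqref{e11}.

\emph{Step 3: the remainder.} The mappings $\gamma_0$ and $\gamma_n$ are injective, and the Jacobians
of their inverses are at most $C\Gamma^{dn}$. Since the sets $\gamma_0(\Pi)$ are disjoint, we also
have $\sum_qa_q(0)\le C\int e^{S_n\varphi}\,dm$. So the norm of $B_q$ on $L^2\times L^2$ is at most
$$
 Ct^{-1}\Gamma^{dn}\le A_n:=C\bigl(\rho^{-1}e^{\norm\varphi_\infty}\Gamma^d\bigr)^n .
$$
Let $u_l$ and $v_l$ be the norms of $\hat u/\omega_y$ and $\hat v/\omega_x$ in $L^2(I_l)$. Apply the
$L^2$ bound to each of the product sets forming $\mathcal N$. The contribution of $\mathcal N$ is at
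most
$$
 CA_n\sum_{2^{k-l}\ge\vartheta^{-n/2}}2^{-\beta(k-l)}(u_lv_k+u_kv_l)
 \le CA_n\vartheta^{\beta n/2}\norm u_{\mathcal H}\norm v_{\mathcal H^*},
$$
by Young's inequality and \eqref{e16}. By \eqref{e15} the coefficient tends to zero. \qed

\section{The proof of the Resonance Creation Theorem}\label{s7}

Let $R(z)=\sum_kz^kL^k$ and $R_j(z)=\sum_kz^kL_j^k$. At first we treat them as formal series of
operators on $C^\infty(X)$.

\begin{lemma}\label{l4}
The following identity holds:
\begin{equation}\label{e21}
 \bigl(1-z^nKR(z)\bigr)^{-1}K=K+z\,L^{n_1}VL\;R_j(z)\;VL^{n_2}.
\end{equation}
\end{lemma}

\proof. The function $Vu$ is supported in $G$ and depends only on $u|_G$. So \eqref{e10} gives
$VL^iV=0$ for $0<i<n$. Therefore
$$
 zVLRV=z^n\,VL^{n_2}RL^{n_1}V .
$$
By \eqref{e13} we have $R_j=R\sum_{k\ge0}(zVLR)^k$. Hence
$$
 zVLR_jV=\sum_{k\ge1}(zVLR)^kV=\sum_{k\ge1}\bigl(z^nVL^{n_2}RL^{n_1}\bigr)^kV .
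$$
Multiply by $L^{n_1}$ on the left and by $L^{n_2}$ on the right. The right-hand side becomes
$\sum_{k\ge1}(z^nKR)^kK$. \qed

\medskip

On $\mathcal H$ the function $R(z)$ is meromorphic in the disc $|z|<2/\rho$. Put
$$
 g(z)=\ell\bigl(R(z)f\bigr).
$$
By \eqref{e17} we have $g(0)=1$. So all but finitely many points $z_0$ of the circle $|z|=1/\rho$ are
neither poles of $R$ nor zeros of $g$. Fix such a point and an integer $N$. In view of Lemma
\ref{l3}, it suffices to find $N$ distinct zeros of the determinant of $\sys_j$ which tend to $z_0$.

Choose $T$ so that the equation $e^{\theta}g(z_0)=1$ has at least $N$ roots with $|\theta|<T$. Remove
from the disc $|z|<\rho^{-1}e^{T/n}$ fixed small closed discs about the poles of $R$, not containing
$0$ or $z_0$. We get a connected open set $\Omega_j$ on which $R(z)$ and $(\rho z)^n$ are bounded
uniformly in $j$.

By Proposition \ref{p2} we have $Ku=\rho^n\bigl(\ell(u)f+\mathcal Eu\bigr)$, where
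$\norm{\mathcal E}\to0$. Hence on $\Omega_j$ the operator $1-z^nKR(z)$ is a rank one perturbation of
the invertible operator $1-(\rho z)^n\mathcal ER(z)$. So its inverse is meromorphic on $\Omega_j$, and
the poles are exactly the roots of the equation
\begin{equation}\label{e22}
 (\rho z)^n\,\ell\Bigl(R(z)\bigl(1-(\rho z)^n\mathcal ER(z)\bigr)^{-1}f\Bigr)=1 .
\end{equation}
Choose $z_j\to z_0$ with $(\rho z_j)^n=1$, and substitute $z=z_je^{\theta/n}$. The left-hand side of
\eqref{e22} converges to $e^\theta g(z_0)$ uniformly for $|\theta|<T$. By the Hurwitz theorem,
\eqref{e22} has at least $N$ distinct roots tending to $z_0$.

Since
$$
 (1-z^nKR)^{-1}=1+z^n(1-z^nKR)^{-1}KR,
$$
each of these roots is a pole of the left-hand side of \eqref{e21}. Smooth functions are dense in
$\mathcal H$ and in $\mathcal H^*$, so the pole survives in a matrix coefficient with smooth $u,v$.
The operator $VL^{n_2}$ and the adjoint of $L^{n_1}VL$ preserve $C^\infty(X)$. Thus \eqref{e21},
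continued analytically from the origin through $\Omega_j$, shows that the root is a pole of a
correlation series of $\sys_j$. By Theorem \ref{known}\,a) it is a zero of the determinant of
$\sys_j$. Theorem \ref{t4} is proved. \qed

\section{The proof of the Variational Principle}\label{s8}

\proof{ of Theorem \ref{t1}.} Let $\Omega$ be the union of an open disc centered at the origin and an
open disc $U$ that meets it. Assume that the radii and the coordinates of the centers are rational.
Let $U'$ be the disc concentric with $U$ of half its radius. The set
$$
 O(U)=\{\,\sys\in\mathcal X^r: U'\ \text{contains a point with}\ |z|>1/\rho_r(\sys)\,\}
$$
is open. By Theorem \ref{t4}, for every $N'$ the smooth systems whose determinants have more than $N'$
distinct zeros in $U'$ are dense in $O(U)$.

Say that a power series is \emph{of type} $(\Omega,N)$ if its product with some polynomial $Q$ extends
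to a holomorphic function on $\Omega$ bounded by $N$. Here we require that $Q(0)=1$, and that the
degree of $Q$ and the moduli of its coefficients are at most $N$. By the Montel theorem this property
is preserved under coefficientwise convergence.

The Taylor coefficients of $\Delta$ are continuous on $\mathcal X^r$. So the set $A(\Omega,N)$ of
systems whose determinant is of type $(\Omega,N)$ is closed. On this set the functions $Q\Delta$ form
a normal family and are equal to $1$ at the origin. Hence the number of their zeros in $U'$ is
bounded. It follows that $A(\Omega,N)\cap O(U)$ is nowhere dense.

Suppose that $\Delta$ has a meromorphic continuation across a point $z_0$ with
$|z_0|=e^{-\lambda_r(\sys)}$. Choose $\Omega$ so that $z_0\in U'$ and $\Delta$ is meromorphic near the
closure of $\Omega$. Then $\sys\in A(\Omega,N)\cap O(U)$ for some integer $N$. There are only countably
many such sets. Together with Theorem \ref{known}\,b) this proves the assertion on $\Delta$.

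The triples $(\sys,u,v)$ for which $C_{u,v}$ is of type $(\Omega,N)$ likewise form a closed subset of
$\mathcal X^r\times C^\infty(X)^2$. For these triples $C_{u,v}$ has at most $N$ poles in $\Omega$. Let
$\sys$ be a smooth system whose determinant has $N+1$ distinct zeros in $U'$. By Theorem
\ref{known}\,a), at each of them some polar Laurent coefficient of $C_{u,v}$ is a nonzero bilinear
form in $(u,v)$. These finitely many forms are simultaneously nonzero on a dense set of pairs. So our
closed set is nowhere dense in $O(U)\times C^\infty(X)^2$.

As before, the circle is therefore the natural boundary of $C_{u,v}$ for a generic triple. By the
Kuratowski--Ulam theorem, for a generic $\sys$ this holds for a generic pair $(u,v)$.

Fix such $\sys$, $u$ and $v$. If $B$ is admissible, then $C_{u,v}(z)=\jb{(1-zL)^{-1}u,v}$ is
meromorphic for $|z|<1/r_{\rm ess}(L|B)$. Hence $r_{\rm ess}(L|B)\ge e^{\lambda_r}$, and
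$r_{\rm int}(L)\ge e^{\lambda_r}$. The opposite inequality is contained in Theorem \ref{known}\,b).
This proves \eqref{e7}. \qed

\medskip

\proof{ of Theorem \ref{t2}.} The inclusion of the disc follows from Theorem \ref{t4}, the density of
smooth systems and the continuity of $\lambda_r$.

In case (W) take $\rho>e^{\lambda_r(\sys)}$ and the space $B$ of Theorem \ref{known}\,b). By the closed
graph theorem, the operator $u\mapsto g\,u\circ\alpha$ on $B$ depends continuously in norm on
$g\in C^r(X)$. For systems close to $\sys$ the resonances of modulus greater than $\rho$ are exactly
the eigenvalues of $L|B$ in this region. So \eqref{e8} follows from the stability of isolated
eigenvalues and the upper semicontinuity of the spectrum.

In cases (M) and (V) fix a rational $s>0$. On the open set $\{\sys:e^{-\lambda_r(\sys)}>s\}$ regard
$\Delta$ as a mapping into the Banach space of continuous functions on the disc $|z|\le s$. It is the
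pointwise limit of the continuous mappings given by its Taylor polynomials. By Baire's theorem its
points of discontinuity form a meagre set. Outside the union of these sets, \eqref{e8} follows from
the Hurwitz theorem. \qed

\medskip

\proof{ of Theorem \ref{t3}.} The proof that $A(\Omega,N)\cap O(U)$ is nowhere dense is valid in every
dimension. If $\Delta$ is meromorphic in $\mathbb C$, then $\sys$ belongs to one of these sets. This
gives a).

Let $O_k$ be the set of smooth systems which, for some $\rho<1/k$, have more than $N(\rho)$ distinct
resonances of modulus greater than $\rho$. It is open in $\mathcal X^\infty$ by Theorem
\ref{known}\,a). Given a smooth $\sys$ and a finite $r$, choose $\rho<1/k$ with $2\rho<\rho_r(\sys)$,
and apply Theorem \ref{t4} to the circle of radius $2\rho$. We obtain elements of $O_k$ tending to
$\sys$ in $\mathcal X^r$. Since $r$ is arbitrary, $O_k$ is dense in $\mathcal X^\infty$. The residual
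set $\bigcap_kO_k$ has the property stated in b). \qed

\end{document}
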